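\documentclass[aps,pre,onecolumn,notitlepage]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\mean}[1]{\left\langle #1\right\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\free}{\mathcal F}
\newcommand{\heat}{\mathcal C}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\fK}{K}
\DeclareMathOperator{\fS}{S}

\begin{document}

\title{The universality class of finite-range Ising models in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical behaviour of the specific heat and the micro-canonical entropy for the 4-dimensional Ising model with interactions of fixed, sufficiently large, finite range. From simulations of the nearest-neighbour model, Lundow and Markstr\"om concluded that the specific heat is bounded, and suggested that discrete or bounded spins separate the Ising model from the $\phi^4$ class. We prove that the finite-range model has a critical specific heat of order $(\ln L)^{1/3}$ on the torus of side $L$, and find the limit law of the energy throughout the scaling window. The law is the same for Ising, $\phi^4$ and bounded $\phi^4$ spins.

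We also prove that for large range the minimum curvature of the entropy, on which their conclusion rests, rises with $L$ up to exponentially large sizes and only then falls to zero. The proofs do not cover the nearest-neighbour model.
\end{abstract}

\maketitle

\section{Introduction}

Above four dimensions the Ising model has a bounded specific heat, and in two dimensions it does not. Dimension four is the borderline. It is also a sharp test of universality, since mean-field theory and the $\phi^4$-model there share their exponents and differ only by powers of a logarithm.

For the nearest-neighbour Ising model, Sokal's inequality \cite{sokal} limits any divergence to a logarithm. The scaling limits of the spin field are Gaussian \cite{adc} and the bubble diagram diverges \cite{dcp}, but neither result shows that the specific heat diverges. Non-rigorous arguments going back to Ref.~\cite{lk} predict the form $|\ln|K-K_c||^{1/3}$, with an amplitude ratio of four, and give the corresponding finite-size scaling \cite{rgj,bzj}. Lundow and Markstr\"om \cite{lm} simulated lattices up to $L=256$ and found that the minimum curvature of the micro-canonical entropy increases with $L$. They inferred that the specific heat is bounded. Later simulations in the loop representation \cite{li} favour a divergence, but do not account for this increase.

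The rigorous results on logarithmic corrections \cite{gk,ht,bbs} concern the $\phi^4$-model at weak coupling. In particular, Ref.~\cite{bbs} finds the divergence of its specific heat on the high-temperature side. Park \cite{park} obtained the limit law of its magnetisation on the torus at the critical point. The law in the whole scaling window is known for the hierarchical $\phi^4$-model \cite{mps}, and is conjectured for the Euclidean models in Refs.~\cite{park,lps}. The hierarchical Ising model has been treated with computer assistance \cite{hhw}. We know of no published proof of the logarithmic divergence for Ising spins with short-range interactions on $\mathbb Z^4$, and no published proof of a limit law for the critical energy in four dimensions.

Our purpose is to supply both for interactions of finite range $R\ge R_0$, and to explain the rising curvature. We prove three theorems.
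\begin{itemize}
\item At the critical point the rescaled energy converges to $x^2+y/\sqrt3$, where $x$ has density proportional to $e^{-x^4/2}$ and $y$ is an independent standard Gaussian. This extends to the whole scaling window, and the specific heat is $(\ln L)^{1/3}$ times an explicit function (Theorem~\ref{th1}).
\item The minimum curvature of the entropy tends to zero like $(\ln L)^{-1/3}$. For large $R$ it first increases, until $\ln L$ is of order $R^4$ (Theorem~\ref{th2}).
\item In the thermodynamic limit the specific heat is unbounded on both sides of $K_c$, with amplitude ratio four (Theorem~\ref{th3}).
\end{itemize}
After the definitions we construct a renormalisation group flow. We then treat the canonical ensemble, the micro-canonical ensemble and the thermodynamic limit, and finally return to the data of Ref.~\cite{lm}.

\section{Definitions}

The spins sit on the torus $(\mathbb Z/L\mathbb Z)^4$, where $L$ is a power of two and $N=L^4$. Fix a smooth function $\rho\ge0$, not identically zero and supported in $[-1,1]^4$, with the symmetries of the cube and a non-negative Fourier transform. The convolution square of a symmetric bump function is an example. For an integer $R$ put
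\begin{equation}
J_x=\frac{\rho(x/R)}{\sum_y\rho(y/R)},\qquad \gamma=\frac{\int|x|^2\rho}{8\int\rho},\qquad
E=\frac12\sum_{x,y}J_{x-y}s_xs_y,\qquad M=\sum_xs_x .
\end{equation}
Let $\mean{\cdot}_0$ be the average over independent spins with a common even law of variance one. The partition function is $Z_L(K,H)=\mean{e^{KE+HM}}_0$ and the free energy is $\free=\lim N^{-1}\ln Z_L$. As in Ref.~\cite{lm}, $U=E/N$, the specific heat is $\heat_L=K^2\mathrm{var}(E)/N$, and $\mathcal G_L$ is the excess kurtosis of $E$.

Put $\Psi(t)=\ln\mean{e^{ts}}_0$ and $\lambda=3-\mean{s^4}_0$. We assume that
\begin{equation}\label{hyp}
\lambda>0,\qquad \Psi(t)<t^2/2\quad(t\neq0),\qquad \Psi(t)=o(t^2)\quad(t\to\infty).
\end{equation}
This holds for Ising spins, where $\Psi=\ln\cosh$ and $\lambda=2$. It also holds for $\phi^4$ spins, whether or not they are restricted to a finite symmetric interval. Indeed, the ratio of their density to the standard Gaussian density is log-concave in $s^2$. The difference of the two densities therefore has sign pattern $-,+,-$ in $s^2$, so strictly convex functions of $s^2$ have smaller mean than in the Gaussian case. Both $s^4$ and $\cosh ts$ are such functions.

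The limit laws are expressed through
\begin{equation}
\Phi(\kappa,\xi)=\int e^{-x^4/2+\kappa x^2+\xi x}\dd x,\qquad v(\kappa)=\partial_\kappa^2\ln\Phi(\kappa,0),\qquad v_*=\max v .
\end{equation}
We consider two limits.
\begin{itemize}
\item[(a)] $R\ge R_0$ is fixed and $L\to\infty$. Here we set $\theta=1/3$.
\item[(b)] $R\to\infty$ and $3\lambda\ln L/(16\pi^2\gamma^2R^4)\to\tau\in(0,\infty)$. Here we set $\theta=\frac13[1-(1+\tau)^{-1/3}]$.
\end{itemize}

The proofs use three large constants, chosen in this order: a power of two $b$, a weight $\Omega$, and $R_0$. Constants $C$ do not depend on $b$ or $\Omega$, constants $C_b$ may depend on $b$, and $O(\cdot)$ may depend on both. None of them depends on $R$, $L$ or the scale.

\section{The Gaussian representation}

We measure lengths in units of $R$. The sites form a torus $\Lambda$ of spacing $1/R$ and volume $|\Lambda|=(L/R)^4$, and $\int$ means $R^{-4}\sum$. The operators $\nabla$ and $\Delta$ are difference quotients, $|\nabla\varphi|^2$ is half the sum of squares over the eight directions, and $\omega(k)$ is the symbol of $-\Delta$. By Poisson summation, uniformly in large $R$, the symbol $J(k)$ is non-negative and rapidly decreasing in the Brillouin zone. Moreover $1-J(k)\asymp\min(1,k^2)$, and $1-J(k)=\gamma_Rk^2+O(k^4)$ with $\gamma_R\to\gamma$.

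If $\varphi$ is Gaussian with covariance symbol $J(k)$, then $Z_L=\EE\exp\sum_x\Psi(\sqrt KR^{-2}\varphi_x+H)$. We shift $\varphi$ by the constant $\eta=HR^2/\sqrt K$ and move $\frac12\int(\varphi^2+z_0|\nabla\varphi|^2)$ from the Gaussian weight to the interaction. Here $z_0$ is a small real parameter. This gives
\begin{align}
Z_L(K,H)&=\mathcal A_L\,e^{-|\Lambda|\eta^2/2}\int\dd\phi\;e^{|\Lambda|\eta\phi}\,\EE\cZ_0(\phi+\zeta),\label{HS}\\
\cZ_0(\varphi)&=\exp\int\left[R^4\Psi(\sqrt KR^{-2}\varphi)-\tfrac12\varphi^2-\tfrac{z_0}2|\nabla\varphi|^2\right].
\end{align}
The factor $\mathcal A_L$ does not depend on $K$ or $H$. The field $\phi$ is constant, while $\zeta$ has no zero mode and has covariance $J/2\mu$, where
\[
\mu=\tfrac12(1-J-z_0J\omega)\asymp\min(1,k^2).
\]

We decompose this covariance with polynomials, following the idea of Ref.~\cite{bau}. Write $\mu=\sin^2\vartheta$ and put
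\begin{equation}
p_j=\left(\frac{\sin b^j\vartheta}{b^j\sin\vartheta}\right)^{32},\qquad W_j=\frac{J}{2\mu}(1-p_j)^3 .
\end{equation}
Each $p_j$ is a polynomial in $\mu$ of degree below $16b^j$. We have $p_0=1$, $p_{j+1}\le p_j\le(b^{2j}\mu)^{-16}$ and $1-p_j\le Cb^{2j}\mu$. Hence $W_j$ increases from $0$ to $J/2\mu$ and has range at most $97b^j$.

Define $W_t$ for real $t$ by linear interpolation. Let $\ell_t=\ell_0b^t$, where $200\le\ell_0<400$ and $R\ell_0$ is a power of two. For $j<t<j+1$ the covariance $\dot W=W_{j+1}-W_j$ has range at most $\ell_{j+1}/2$, and
\begin{equation}\label{cov}
0\le\dot W(k)\le C_b\ell_j^2\min\{(\ell_j|k|)^4,(\ell_j|k|)^{-34}\},\qquad
0\le\frac J{2\mu}-W_j\le\frac{C}{k^2(1+\ell_j|k|)^{32}} .
\end{equation}
Writing $\int_q$ for $\int\dd^4q/(2\pi)^4$, we also get
\begin{equation}\label{bub}
\sB_t=\int_qW_t(q)^2=\frac{t\ln b}{8\pi^2(\gamma_R-z_0)^2}+O(1).
\end{equation}
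Let $\cZ_t(\varphi)=\EE\cZ_0(\varphi+\zeta)$, where $\zeta$ now has covariance $W_t$. The small parameter $\epsilon_t$ and the unit of field $h_t$ are defined by
\begin{equation}
\epsilon_t^{-4}=\frac{R^4}\lambda+\frac{3t\ln b}{16\pi^2\gamma^2},\qquad h_t=\frac1{\epsilon_t\ell_t}.
\end{equation}

\section{One renormalisation step}

The polymer coordinates used here, and the way local terms are cancelled, come from Refs.~\cite{by,brydges,bs}. We need only a first-order version, which we prove in full.

\subsection{Polymers and norms}

At scale $j$ we cut $\Lambda$ into blocks $B$ of side $\ell_j$. We always stop before the side of $\Lambda$ is less than $b\ell_j$. A polymer $X$ is a union of $|X|$ blocks. Blocks sharing a corner are adjacent, and $X^*$ is $X$ together with its adjacent blocks. A connected polymer is small if $|X|\le64$ and large otherwise.

Primes refer to scale $j+1$, and the closure $\bar X$ is the least polymer of that scale containing $X$. A walk of $2|X|$ steps visits all blocks of a connected $X$, and any $b$ consecutive blocks of the walk meet at most 16 blocks of the next scale. For $b\ge256$ it follows that
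\begin{equation}\label{geo}
|\bar X|\le|X|/2\quad(X\text{ large}),\qquad |\bar X|\le\min(16,|X|)\quad(X\text{ small}).
\end{equation}

Dropping the index $j$, put
\[
\|\varphi\|_X=h^{-1}\max_{|\alpha|\le3}\ell^{|\alpha|}\sup_{X^*}|\nabla^\alpha\varphi|,\qquad \cN_Y=h^{-2}\ell^{-4}\int_Y\varphi^2 .
\]
Let $\cS_B$ be the square of the part of $\|\varphi\|_B$ with $|\alpha|=2,3$. On $B^*$ a real field is within $C\sqrt{\cS_B}$ of an affine function in this norm. Hence $4c\|\varphi\|_B^2\le\cN_B+\cS_B$ for an absolute $c>0$. We use the weight
\[
G(X)=\exp\sum_{B\subset X}(\cS_B-\cN_B).
\]
Fields may be complex, with $\|\mathrm{Im}\,\varphi\|_X<1$. All weights are evaluated at $\mathrm{Re}\,\varphi$.

We seek a representation
\begin{equation}\label{rep}
\cZ_j=e^{-u|\Lambda|}\sum_XI^{\Lambda\setminus X}\prod_iQ(X_i),\qquad I^Y=e^{-V(Y)},\qquad
V(Y)=\int_Y\left(\frac g{24}\varphi^4+\frac\nu2\varphi^2+\frac z2|\nabla\varphi|^2\right),
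\end{equation}
where the $X_i$ are the components of $X$. The activity $Q(X)$ is even and holomorphic in $\varphi|_{X^*}$, and covariant under the symmetries of the block lattice. Its norm is $\|Q\|=\sup\Omega^{|X|}|Q(X)|/G(X)$, taken over connected $X$ and over fields. The scaled couplings are
\[
\hat u=u\ell^4,\qquad\hat\nu=\nu\ell^2/\epsilon^2,\qquad\hat z=z/\epsilon^2,\qquad\hat g=g/\epsilon^4 .
\]
We call $V$ admissible if $|\hat g-1|\le1/4$, $|\hat\nu|\le b^{-2}/2$ and $|\hat z|\le c/8$.

Under the weaker conditions $|\hat g-1|\le1/2$, $|\hat\nu|\le1$ and $|\hat z|\le c/4$, the quartic term dominates the quadratic one at each site. Thus for any set $Y\subset B$,
\begin{equation}\label{stab}
|I^Y|\le C\exp(-2\cN_Y+c\|\varphi\|_B^2).
\end{equation}
In particular $|I^B|\le CG(B)e^{-c\|\varphi\|_B^2}$, and the last factor absorbs polynomials in $\|\varphi\|_B$.

At scale zero we take $u_0=0$, $\nu_0=1-K$, $g_0=\lambda K^2R^{-4}$ and the given $z_0$. Suppose that these are admissible, so that $K=1+O(R^{-2})$. The factor of $\cZ_0$ belonging to one block also satisfies Eq.~\eqref{stab}. At sites where the argument $t$ of $\Psi$ is small, this follows from Taylor's formula. At the other sites, $|e^{\Psi(t)}|\le e^{\Psi(\mathrm{Re}\,t)}$ and Eq.~\eqref{hyp} bound the exponent by a negative constant times $R^2(\mathrm{Re}\,\varphi/h)^2$.

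Write this factor as $I^B+Q(B)$. If $\|\varphi\|_B\le R^{1/12}$, the exponents differ by $O(R^{-2}\|\varphi\|_B^6)=O(R^{-3/2})$. Otherwise we use the factor $e^{-c\|\varphi\|_B^2}$. In both cases $|Q(B)|\le CR^{-3/2}G(B)$. With $Q(X)=\prod_{B\subset X}Q(B)$ we obtain Eq.~\eqref{rep} and $\|Q_0\|\le\epsilon_0$.

\subsection{The step}

\begin{lemma}\label{step}
There is a constant $C_*\ge1$ with the following property. If Eq.~\eqref{rep} holds at scale $j$, with $V$ admissible and $\|Q\|\le C_*\epsilon_j$, then it holds at scale $j+1$ with $\|Q'\|\le C_*\epsilon_{j+1}$. The four couplings change by $O(\epsilon_j)$ in the units of scale $j$. The new quantities depend holomorphically on the old. The same holds with $\cZ_t$, $j\le t\le j+1$, in place of $\cZ_{j+1}$.
\end{lemma}

\begin{proof}
Let $\zeta$ have covariance $\dot W$, or a fraction of it.

\emph{Two basic bounds.} Sobolev's inequality bounds $\epsilon^{-2}\sum_{B\subset X}\|\zeta\|_B^2$ by a quadratic form in derivatives of order at most six. By Eq.~\eqref{cov}, the product of this form with the covariance has norm at most $C_b$ and trace at most $C_b|X|$. Hence, for some $c_b>0$,
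\begin{equation}\label{gauss}
\EE\exp\Big(c_b\epsilon^{-2}\sum_{B\subset X}\|\zeta\|_B^2\Big)\le2^{|X|}.
\end{equation}
Put $\tilde G(X)=\exp\sum_{B\subset X}(2\cS_B-\cN_B/2)$. Then $G(B,\varphi+s\zeta)\le\tilde G(B,\varphi)e^{3\|\zeta\|_B^2}$ for $0\le s\le1$.

Below we choose $\delta V$, including a constant term $\delta u$, with scaled coefficients at most $C\|Q\|/\Omega$. Put $\tilde I=e^{-V-\delta V}$. It obeys Eq.~\eqref{stab} at both scales. Since $b/2\le h/h'\le b$, for a polymer $Y\subset B'$ we have $\sum_{B\subset Y}\cN_B\ge b^2\cN'_Y$ and $\sum_{B\subset Y}\cS_B\le4b^{-2}\cS'_{B'}$. Therefore, whenever $X\subset X'$,
\begin{equation}\label{main}
|\tilde I^{X'\setminus X}|\,\tilde G(X)\le C^{|X'|}G'(X')\,e^{-cs^2},\qquad s=\|\varphi\|'_{X'} .
\end{equation}

\emph{Local parts.} Given a block $B$, write $\varphi=\varphi_1+\varphi_2+\varphi_3+\varphi_4$. Here $\varphi_1$ is the block average. The function $\varphi_2$ is linear and odd about the centre of $B$, and has the block-averaged central gradient of $\varphi$. The function $\varphi_3$ is quadratic, even and of block average zero, and has the block-averaged central Hessian of $\varphi$. If $X\supset B$ is small and $X'=\bar X$, Taylor's formula gives $\|\varphi_i\|_X\le Csb^{-i}$.

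For an even function $F$ of $\varphi|_{X^*}$, let $\Loc_BF$ be the sum of the Taylor coefficients of $t\mapsto F(\sum_it^i\varphi_i)$ up to order four. It does not involve $\varphi_4$. If $F$ is holomorphic and $|F|\le1$ on the unit ball, Cauchy's estimate in $t$ gives
\begin{equation}\label{loc}
|\Loc_BF|\le C(1+\|\varphi\|_B)^4,\qquad
|F-\Loc_BF|\le C\Big(\frac{1+s}b\Big)^5\quad\text{if }1+s\le b/C .
\end{equation}

For small $X$ take $F(X)=I^{-X}\,\EE Q(X,\varphi+\zeta)$, which is at most $C\|Q\|\Omega^{-|X|}$ on the unit ball. Let $P_B=\sum_{X\supset B}|X|^{-1}\Loc_BF(X)$, summed over small $X$. By symmetry, $P_B$ is a linear combination of $1$, $\varphi_1^2$, $\varphi_1^4$, $|\nabla\varphi_2|^2$ and $\varphi_1\Delta\varphi_3$. The local parts of the integrals over $B$ of $1$, $\varphi^2$, $\varphi^4$, $|\nabla\varphi|^2$ and $\Delta(\varphi^2)$ are related to these five monomials by a triangular matrix with bounded inverse in scaled units. We can thus choose $\delta V$ and a number $y$, of scaled size at most $C\|Q\|/\Omega$, such that
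\[
\Loc_B\Pi_B=-P_B,\qquad \Pi_B=\delta V(B)-y\int_B\Delta(\varphi^2).
\]

We have $\int_B\Delta(\varphi^2)=\sum_{B_1}\Theta(B,B_1)$, where $B_1$ shares a face with $B$ and the flux $\Theta$ is antisymmetric. Define
\[
T(B,X)=|X|^{-1}\Loc_BF(X)\quad(X\supsetneq B\text{ small}),\qquad T(B,B_1)=-\tfrac y2\Theta(B,B_1).
\]
Define $T(B,B)$ by the condition $\sum_XT(B,X)=0$, and put $T=0$ in all other cases.

\emph{The new activity.} In Eq.~\eqref{rep}, evaluated at $\varphi+\zeta$, substitute
\[
I^B(\varphi+\zeta)=\tilde I^B(\varphi)+\delta I(B),\qquad
Q(X,\varphi+\zeta)=\check Q(X)+\sum_BT(B,X)\tilde I^X(\varphi),
\]
and expand. Each factor other than a plain $\tilde I^B$ is given a hull. The hull is $B$ for $\delta I(B)$ and $X$ for $\check Q(X)$. For $T(B,X)\tilde I^X$ it is the cube of blocks within 64 steps of $B$.

Collect the terms for which the union of the hulls has closure $X'$. Remove the factor $\tilde I^{\Lambda\setminus X'}$, take the expectation, and multiply by $\exp\int_{X'}\delta u$. This defines $Q'(X')$. Hulls are connected and $\zeta$ has range at most $\ell'/2$, so $Q'$ factorises over the components of $X'$. We have obtained Eq.~\eqref{rep} at scale $j+1$, and the construction preserves symmetry and holomorphy.

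\emph{Terms with several factors, or a large one.} By Eq.~\eqref{stab} and the mean value theorem,
\[
|\delta I(B)|\le C(\|\zeta\|_B+\|Q\|)\,e^{C\|\zeta\|_B^2}\tilde G(B).
\]
In view of Eq.~\eqref{gauss}, each factor living on a block or a small set costs $O(\epsilon)\tilde G$. A factor on a large set $X$ costs $\|Q\|(2/\Omega)^{|X|}\tilde G$. For a given connected $X'$ there are at most $C_b^{|X'|}$ terms.

By Eq.~\eqref{geo}, $|X'|$ is at most 16 times the number of factors of the first kind, plus half the number of blocks in large sets. Using Eq.~\eqref{main}, the terms with at least two factors sum to $O(\epsilon^2)(C_b\Omega^{-2})^{|X'|}G'$. The terms with a single large factor sum to at most $\|Q\|(C_b\Omega^{-2})^{|X'|}G'$. For large $\Omega$ these contribute at most $\frac14\|Q\|+O(\epsilon^2)$ to $\|Q'\|$.

\emph{Terms with one small factor.} The terms with a single factor $T(B,X)\tilde I^X$ have a hull depending only on $B$, and so they cancel. Next,
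\[
\EE\,\delta I(B)=\tilde I^B\delta V(B)+\mathcal E,\qquad |\mathcal E|\le[C_b\epsilon+O(\epsilon^2)]\tilde G(B).
\]
Put $\tilde F(X)=\tilde I^{-X}\EE Q(X,\varphi+\zeta)$, so that $\tilde F-F=O(\epsilon^2)$ on the unit ball. By the choice of $T$, and up to errors $O(\epsilon^2)$ in norm, the remaining terms are $\tilde I^{X'}$ times
\[
|X|^{-1}\sum_{B\subset X}(1-\Loc_B)\tilde F(X)\quad(|X|>1),\qquad
(1-\Loc_B)\big(\tilde F(B)+\Pi_B\big)\quad(X=B).
\]
Each is at most $Cb^{-5}\|Q\|\Omega^{-|X|}G'(X')$. For $1+s\le b/C$ this follows from Eqs.~\eqref{main} and \eqref{loc}. For larger $s$ we bound the pieces separately by Eq.~\eqref{main} and use $(1+s)^4e^{-cs^2}\le Cb^{-5}$. At most $Cb^4$ small sets have closure $X'$.

Altogether,
\[
\|Q'\|\le(Cb^{-1}+\tfrac14)\|Q\|+C_b\Omega\epsilon+O(\epsilon^2).
\]
Choose $b$ with $Cb^{-1}\le1/4$, then $\Omega$, then $C_*=4C_b\Omega$, and finally $R_0$.
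\end{proof}

All these operations are local. The couplings therefore do not depend on $L$, and the recursion can be run on the infinite lattice.

\section{The flow and the critical point}

Lemma~\ref{step} is too crude to give the flow of the couplings. We combine it with Polchinski's equation \cite{pol}, integrated as in Ref.~\cite{kks}. The lemma supplies the bounds which close the hierarchy.

\subsection{Taylor kernels}

For $\|\varphi\|_\Lambda<1$, the sum in Eq.~\eqref{rep} is $I^\Lambda$ times the partition function of a hard-core gas. Its activities $I^{-X}Q(X)$ are $O(\epsilon)(C/\Omega)^{|X|}$. For large $\Omega$ the Koteck\'y--Preiss theorem \cite{kp} gives
\begin{equation}\label{clu}
-\ln\cZ_j=u|\Lambda|+V(\Lambda)+\sum_{X\text{ connected}}\Xi(X),\qquad
\sum_{X\supset B}e^{|X|}\sup|\Xi(X)|=O(\epsilon),
\end{equation}
where $\Xi(X)$ is holomorphic in $\varphi|_{X^*}$ on the unit ball.

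For $\sum k_i=0$, let $\Gamma_n(k_1,\dots,k_n)$ be the $n$th derivative of $-|\Lambda|^{-1}\ln\cZ_t$ at $\varphi=0$ in the directions $e^{ik_1x},\dots,e^{ik_nx}$, in the limit $L\to\infty$. By Eq.~\eqref{clu} the limit exists, is smooth in $k$, and is continuous in $t$, $K$ and $z_0$. If the hypotheses of Lemma~\ref{step} hold at scale $j$, Cauchy's estimate gives, for $j\le t\le j+1$ and $n\le8$,
\begin{equation}\label{apr}
\ell^4h^n\left(\Gamma_n-\Gamma_n^{(j)}\right)=O(\epsilon).
\end{equation}
Here $\Gamma_0^{(j)}=u_j$, $\Gamma_2^{(j)}=\nu_j+z_j\omega(k)$, $\Gamma_4^{(j)}=g_j$, and the other $\Gamma_n^{(j)}$ vanish. The same bound holds after two derivatives $\ell^{-1}\partial_k$. For kernels, $O(\cdot)$ includes a factor $(1+\ell\max|k_i|)^{3n}$. The exponent never exceeds 24 below, so Eq.~\eqref{cov} makes all loop integrals converge.

Let $\bar u_t,\bar\nu_t,\bar g_t$ be $\Gamma_0,\Gamma_2,\Gamma_4$ at zero momentum. Let $\bar z_t$ be half the second derivative of $\Gamma_2(k,-k)$ along an axis at $k=0$. By Eq.~\eqref{apr} these agree with the couplings of $V_j$ up to $O(\epsilon)$ in scaled units.

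The heat equation for $\cZ_t$ gives
\begin{equation}\label{pol}
\dot\Gamma_n(k)=\frac12\int_q\dot W(q)\Gamma_{n+2}(k,q,-q)-\frac12\sum_S\dot W(k_S)\,\Gamma_{|S|+1}\Gamma_{n-|S|+1}.
\end{equation}
The sum is over subsets $S\subset\{1,\dots,n\}$ of odd size, and $k_S=\sum_{i\in S}k_i$. The two kernels carry the momenta in $S$ and in its complement, completed to sum zero. In the units of Eq.~\eqref{apr}, both terms have a factor $\ell^{-2}h^{-2}=\epsilon^2$.

\subsection{The critical point}

Let $K$ be real. Since $\dot W(k)=O(k^4)$, the second term of Eq.~\eqref{pol} does not contribute to the flow of the four barred couplings. A first use of Eq.~\eqref{apr} gives $\dot{\bar\nu}=O(\epsilon^4\ell^{-2})$ and $\dot{\bar g}=O(\epsilon^7)$. It also gives
\begin{equation}\label{six}
\dot\Gamma_6(0,0,0,0,q,-q)=-6\bar g^2\dot W(q)+O(\epsilon^9\ell^2),\qquad
\partial_k^2\dot\Gamma_4(k,-k,q,-q)\big|_{k=0}=O(\epsilon^7\ell^2).
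\end{equation}
The main term comes from the twelve sets $S$ of size three which separate $q$ from $-q$. Every other non-zero term contains $\Gamma_6$, $\Gamma_8$ or a momentum derivative of $\Gamma_4$, and these are $O(\epsilon)$ in scaled units.

We integrate Eq.~\eqref{six} from $0$ to $t$. The factor $\ell^2$ grows geometrically while $\epsilon$ and $\bar g$ vary slowly, so $\bar g$ may be replaced by its final value. Initially $\Gamma_6=O(\epsilon_0^8)$ and $\Gamma_4$ does not depend on momentum. With $e_t=\epsilon_t+b^{-t}$, the two kernels are therefore $-6\bar g^2W_t(q)+O(\epsilon^8e_t\ell^2)$ and $O(\epsilon^7\ell^2)$. Inserting them in Eq.~\eqref{pol} gives
\begin{equation}\label{gflow}
\dot{\bar g}=-\tfrac32\bar g^2\dot\sB+O(\epsilon^8e_t),\qquad\dot{\bar z}=O(\epsilon^7),\qquad
\frac1{\bar g_t}=\frac1{g_0}+\frac32\sB_t+O(\epsilon_t^{-3}).
\end{equation}
For the last formula we used $\int_0^t\epsilon_s^p\dd s=O(\epsilon_t^{p-4})$, valid for $0<p<4$.

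Now consider the point $(\bar\nu_t\ell_t^2,\bar z_t)/\epsilon_t^{5/2}$. Its initial value is determined by $(1-K,z_0)$, and we let it range over the square $[-1,1]^2$. While the point stays in the square, $\hat\nu_j$ and $\hat z_j$ are $O(\epsilon_j^{1/2})$, and Eqs.~\eqref{bub} and \eqref{gflow} give $|\hat g_j-1|\le1/8$. By induction, Lemma~\ref{step} and the estimates above hold up to, and slightly beyond, the first time the point meets the boundary.

Whenever a coordinate has modulus one, it moves strictly outwards. For the first coordinate this is because $\epsilon^4\ll\epsilon^{5/2}$. For the second it is because $\epsilon^7\ll|\mathrm d\epsilon^{5/2}/\mathrm dt|\asymp\epsilon^{13/2}$. The exit time is thus continuous wherever it is finite. If every trajectory left the square, the exit point would be a continuous retraction of the square onto its boundary, which is impossible.

Hence some initial point gives a trajectory which never leaves. We call its coupling $K_c$, and keep its $z_0$ fixed from now on.

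\subsection{Dependence on the temperature}

Let $K=K_c+w$ with $w$ complex, and define
\[
r_j=\frac{b^{-2}}{4|\partial_K\hat\nu_j(K_c)|}.
\]
We claim that Lemma~\ref{step} applies at scale $j$ for $|w|\le r_j$, and that on this disc
\begin{equation}\label{disc}
\hat\nu_j=\hat\nu_j(K_c)-\frac{w}{4b^2r_j}+O(\epsilon_j),\qquad
\hat g_j=\hat g_j(K_c)+O(\epsilon_j),\qquad
\hat z_j=\hat z_j(K_c)+O(\epsilon_j).
\end{equation}
This is clear for $j=0$. Suppose that it holds at scales $i<j$. The increment at step $i$ is holomorphic and $O(\epsilon_i)$, in the units of scale $i$, on the disc of radius $r_i$. Cauchy's estimate gives $\partial_K\nu_{i+1}=(1+O(\epsilon_i))\partial_K\nu_i$ at $K_c$, and so $r_{i+1}/r_i=b^{-2}(1+O(\epsilon_i))$.

For $|w|\le r_j$, the Taylor remainder of order $m$ of that increment is $O(\epsilon_i)(r_j/r_i)^m$. We take $m=1$ for $g$ and $z$, and $m=2$ for $\nu$. After conversion to the units of scale $j$, the sums over $i$ are geometric. This proves Eq.~\eqref{disc}, which in turn implies admissibility.

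The same argument applies to $u$ with $m=3$. The constant and linear terms of $u_j$ converge as $j\to\infty$, with tails $O(\epsilon_j\ell_j^{-4})$ on the disc.

At $K_c$, put $\sA_t=-\partial_K\bar\nu_t$ and $\sC_t=-\partial_K^2\bar u_t$. Then $\sA_0=1$, $\sC_0=0$ and $\sA_j\asymp\epsilon_j^2\ell_j^{-2}/r_j$. By Cauchy's estimate, Eq.~\eqref{apr} remains true after two derivatives $r_j\partial_K$. In these units Eq.~\eqref{disc} shows that $\partial_K\Gamma_2=-\sA+O(\epsilon)$, and that $\partial_K^2\Gamma_2$, $\partial_K\Gamma_4$, $\partial_K^2\Gamma_4$ and $\partial_K\Gamma_6$ are $O(\epsilon)$. Differentiating Eq.~\eqref{pol} therefore gives $\dot\sA=O(\epsilon^3\sA)$ and
\[
\partial_K\dot\Gamma_4(0,0,q,-q)=2\bar g\sA\dot W(q)+O(\epsilon^5\sA\ell^2),\qquad
\partial_K^2\dot\Gamma_2(q,-q)=-2\sA^2\dot W(q)+O(\epsilon\sA^2\ell^2).
\]
The initial values are $O(\epsilon_0^4)$ and $0$. Integrating and inserting as before, we get
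\begin{equation}\label{Aflow}
\dot\sA=-\tfrac12\bar g\sA\dot\sB+O(\epsilon^4e_t\sA),\qquad
\dot\sC=\tfrac12\sA^2\dot\sB+O(e_t\sA^2).
\end{equation}

By Eqs.~\eqref{gflow} and \eqref{Aflow}, the derivative of $\ln(\sA^3/\bar g)$ is $O(\epsilon^4e_t)$, whose integral over all $t$ is $O(\epsilon_0)$. Put $\sD=3\sA^2/\bar g$. The same equations give $\dot\sD-3\dot\sC=O(\epsilon^4e_t\sD)$. Hence
\begin{equation}\label{D}
\sD_t=\frac3{g_0}\left(\frac{g_0}{\bar g_t}\right)^{1/3}(1+O(\epsilon_0)),\qquad
\sC_t=\frac{\sD_t-\sD_0}3+O(\epsilon_t\sD_t),
\end{equation}
where the factor $1+O(\epsilon_0)$ converges as $t\to\infty$.

To summarise, there are constants $f_c$ and $U_c$ such that, uniformly for $|w|\le r_n$ as $\epsilon_n\to0$,
\begin{equation}\label{sum}
\begin{gathered}
-u_n=f_c+R^4U_cw+\tfrac12\sC_nw^2+o(\ell_n^{-4}),\\
\nu_n=-\sA_nw+o(\epsilon_n^2\ell_n^{-2}),\qquad g_n\sim\bar g_n,\qquad \hat z_n\to0 .
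\end{gathered}
\end{equation}
Here and below, barred and sans-serif quantities are taken at $K_c$.

\section{Canonical properties: the scaling window}

Let $t$ be given by $\ell_t=L/R$, and put
\[
D_L=\sD_t/R^4,\qquad w_L=(ND_L)^{-1/2},\qquad M_L=R^2|\Lambda|^{3/4}(12/\bar g_t)^{1/4}K_c^{-1/2}.
\]

\begin{theorem}\label{th1}
Assume Eq.~\eqref{hyp}. In both limits (a) and (b), for all real $\kappa$ and $\xi$,
\begin{equation}\label{law}
\mean{e^{\kappa w_L(E-NU_c)+\xi M/M_L}}_{K_c}\to e^{\theta\kappa^2/2}\,\frac{\Phi(\kappa,\xi)}{\Phi(0,0)} .
\end{equation}
In limit (a), $D_L\sim a(\ln L)^{1/3}$ and $M_L\sim a'L^3(\ln L)^{1/4}$ for some $a,a'>0$. In limit (b), $D_L\to3(1+\tau)^{1/3}/\lambda$. In both,
\begin{equation}\label{heat}
\heat_L(K_c+\kappa w_L)\sim K_c^2D_L\,[\theta+v(\kappa)],\qquad
\mathcal G_L(K_c+\kappa w_L)\to\frac{v''(\kappa)}{[\theta+v(\kappa)]^2}.
\end{equation}
\end{theorem}

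\begin{proof}
The statements about $D_L$ and $M_L$ follow from Eqs.~\eqref{bub}, \eqref{gflow} and \eqref{D}. These also give $\sC_t/\sD_t\to\theta$.

Fix $\kappa$, and stop the flow at a scale $n$ such that $t-n$ is large but bounded. Since $w_L\asymp b^{-2(t-n)}r_n$, we can arrange that $|\kappa|w_L\le r_n$. The torus has a bounded number of blocks. The quantities $\bar g$, $\sA$ and $\sC$ at scales $n$ and $t$ are asymptotically equal.

In Eq.~\eqref{HS} we may replace $\cZ_0$ by $\cZ_n$ and give $\zeta$ the remaining covariance $J/2\mu-W_n$. By Eq.~\eqref{cov}, the bound \eqref{gauss} then holds for this $\zeta$, with constants depending on $t-n$. In particular $\|\zeta\|_\Lambda\to0$ in probability. By Eqs.~\eqref{rep} and \eqref{stab},
\[
e^{u_n|\Lambda|}\cZ_n=I^\Lambda+O(\epsilon_n)G(\Lambda),\qquad |I^\Lambda|=O(G(\Lambda)).
\]
Moreover $G(\Lambda,\phi+\zeta)\le\exp(-\phi^2/2h_n^2+3\sum_B\|\zeta\|_B^2)$, which gives uniform integrability.

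Substitute $x=(|\Lambda|\bar g_t/12)^{1/4}\phi$, $K=K_c+\kappa w_L$ and $H=\xi/M_L$. By Eq.~\eqref{sum},
\[
e^{|\Lambda|\eta\phi}I^\Lambda(\phi+\zeta)\to e^{-x^4/2+\kappa x^2+\xi x}
\]
in probability, while $|\Lambda|\eta^2\to0$. Finally,
\[
-|\Lambda|u_n=|\Lambda|f_c+\kappa w_LNU_c+\theta\kappa^2/2+o(1).
\]
Dividing by $Z_L(K_c,0)$ proves Eq.~\eqref{law}. Convergence of moment generating functions on the real line implies convergence of their derivatives, which gives Eq.~\eqref{heat}.
\end{proof}

Thus at $K_c$ the pair $(w_L(E-NU_c),M/M_L)$ converges in law to $(x^2+\sqrt\theta\,y,\,x)$, with $x$ and $y$ as in the introduction. The term $x^2$ is the energy of the zero mode, and $y$ collects all the other modes. For fixed $R$ the window has width of order $L^{-2}(\ln L)^{-1/6}$, and the kurtosis at $K_c$ tends to about $0.51$.

\section{Micro-canonical quantities}

The entropy near $U_c$ can be read off from the critical energy distribution \cite{bw}. The values of $E$ need not lie on a lattice, so we smooth the density of states over a small fraction of the window. For $\delta>0$ put
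\[
\fS_{L,\delta}(U)=\frac1N\ln\mean{\exp\left[K_c(E-NU)-\frac{w_L^2(E-NU)^2}{2\delta}\right]}_0,\qquad \fK_{L,\delta}=-\fS_{L,\delta}' .
\]
The curvature $\fK'$ is the quantity studied in Ref.~\cite{lm}, where it is likewise extracted after smoothing. By $\min\fK'$ we mean its minimum over $|U-U_c|\le u_*/(Nw_L)$, for a sufficiently large fixed $u_*$. We let $\delta\to0$ after $L\to\infty$.

\begin{theorem}\label{th2}
In both limits (a) and (b),
\begin{equation}\label{kmin}
D_L\min\fK'\to\frac{1+\theta-v_*}{\theta(1+\theta)},\qquad\text{where }1<v_*<\frac43 .
\end{equation}
In limit (a), $\min\fK'$ is therefore asymptotic to a positive constant times $(\ln L)^{-1/3}$. In limit (b) it converges to a function of $\tau$ which is negative for small $\tau$, increases strictly to a positive maximum, and then decreases strictly to zero.
\end{theorem}

\begin{proof}
Put $u=Nw_L(U-U_c)$. Up to an affine function, $N\fS_{L,\delta}$ is the logarithm of the law of $w_L(E-NU_c)$ at $K_c$, convolved with a Gaussian of variance $\delta$. By Theorem~\ref{th1} this convolution converges, locally uniformly with all derivatives, to the density of $x^2+\sqrt\sigma\,y$, where $\sigma=\theta+\delta$.

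A rescaling of $x$ shows that this density is proportional to $e^{-u^2/2\sigma}\Phi(u/\sqrt{\sigma(1+\sigma)},0)$. Since $Nw_L^2=1/D_L$, we obtain
\[
D_L\fK'_{L,\delta}\to\frac1\sigma\left[1-\frac1{1+\sigma}\,v\Big(\frac{u}{\sqrt{\sigma(1+\sigma)}}\Big)\right].
\]
Minimising over $u$ and letting $\delta\to0$ gives the formula in Eq.~\eqref{kmin}.

Next we bound $v_*$. Put $m=\partial_\kappa\ln\Phi(\kappa,0)$, so that $m'=v$. Integration by parts gives $v=\frac12+\kappa m-m^2$, and hence
\[
v'=m(1-v)+v(v-\tfrac12)/m .
\]
Laplace's method gives $v\sim2m^2\to0$ as $\kappa\to-\infty$, and $v=1+1/(2\kappa^2)+O(\kappa^{-4})$ as $\kappa\to\infty$. So the maximum is attained and exceeds one.

At a point where $v=\frac57m$ we have $(v-\frac57m)'=m-\frac57m^2-\frac5{14}<0$. Therefore $v<\frac57m$ everywhere. At a point where $v=\frac43$ we would then have $m>\frac{28}{15}$, and so $v'=-\frac m3+\frac{10}{9m}<0$. Thus $v$ never reaches $\frac43$.

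In limit (b), $D_L\to3/[\lambda(1-3\theta)]$, so that
\begin{equation}\label{cross}
\min\fK'\to\frac\lambda3\left[\frac{4v_*}{1+\theta}-\frac{v_*-1}\theta-3\right].
\end{equation}
As $\tau$ increases, $\theta$ increases from $0$ to $1/3$. The bracket vanishes at $\theta=v_*-1$ and at $\theta=1/3$. Its derivative changes sign once, from positive to negative, at $\theta=[2\sqrt{v_*/(v_*-1)}-1]^{-1}$, which lies between these zeros.
\end{proof}

The complete-graph computation in Ref.~\cite{lm5} gives $\frac32v_*=1.657\ldots$, so $v_*\approx1.105$. The curvature thus becomes positive at $\tau\approx2.1$. It has its maximum at $\theta\approx0.182$, that is, at $\tau\approx9.7$. The rise has a simple cause. The density of $x^2$ is not log-concave near zero, and the Gaussian part, which smooths it, only builds up as $\ln L$ grows.

\section{The asymptotic specific heat}

Let $\mathcal U(K)$ be either one-sided derivative of $\free(K,0)$.

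\begin{theorem}\label{th3}
Assume Eq.~\eqref{hyp} and fix $R\ge R_0$. As $w\to0^\pm$,
\begin{equation}
\mathcal U(K_c+w)-U_c\sim a_\pm\,w\,|\ln|w||^{1/3},\qquad a_-=2^{-1/3}a/3,\qquad a_+=4a_- .
\end{equation}
In particular the specific heat is unbounded on both sides of $K_c$. For Ising spins, $K_c$ is the usual critical coupling.
\end{theorem}

\begin{proof}
Fix a large scale $n$ and real $w,\eta$ with $|w|\le r_n$ and $|\eta|h_n\ell_n^4\le b^{-2}$. Put
\[
\mathsf M=\ell_n^4\max_\phi\left(\eta\phi-\frac{\nu_n}2\phi^2-\frac{g_n}{24}\phi^4\right)\ge0 .
\]
The maximum is attained at some $\phi_*$ with $|\phi_*|\le h_n/2$. We claim that, up to a constant independent of $w$, $\eta$ and $n$,
\begin{equation}\label{fe}
R^4\free=-u_n+\ell_n^{-4}\left[\mathsf M+O(\epsilon_n^{1/2})\right].
\end{equation}
We again use Eq.~\eqref{HS} with $\cZ_n$, but now the number of blocks $\mathsf n$ tends to infinity. The term $\eta^2/2$ is smaller than the error. We distribute $e^{|\Lambda|\eta\phi}=e^{\eta\int\varphi}$ over the blocks.

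For the upper bound, let $\mathcal T_B$ be the square of the part of $\|\zeta\|_B$ with $|\alpha|\ge1$. A block outside $X$ in Eq.~\eqref{rep} contributes at most $e^{\mathsf M+\mathcal T_B}$. The weight of a block inside $X$ is at most $e^{1+\mathcal T_B}$. Summing over the components of $X$ costs $e^{O(\epsilon_n)\mathsf n}$.

Every term of $\mathcal T_B$ contains a gradient, which cancels the pole in Eq.~\eqref{cov}. The proof of Eq.~\eqref{gauss} therefore gives $\EE\exp\sum_B\mathcal T_B\le e^{O(\epsilon_n^2)\mathsf n}$. In one fixed block we keep a factor $Ce^{-\cN_B/2}$, which bounds the $\phi$-integral independently of $\mathsf n$.

For the lower bound we use $\cZ_n>0$ and restrict to $|\phi-\phi_*|\le\epsilon_n^{1/2}h_n$ and $\|\zeta\|_\Lambda\le\epsilon_n^{1/2}$. Equation~\eqref{cov} gives $\EE\|\zeta\|_B^2=O(\epsilon_n^2)$, so the condition on $\zeta$ fails in a given block with probability $O(\epsilon_n)$. Symmetric convex events are positively correlated under a centred Gaussian measure \cite{royen}. The condition thus holds in all blocks with probability at least $e^{-O(\epsilon_n)\mathsf n}$. On this event Eq.~\eqref{clu} applies, and it completes the proof of Eq.~\eqref{fe}.

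Now take $\eta=0$ and choose $n$ with $r_{n+1}<|w|\le r_n$. Then $\sD_nw^2\asymp\ell_n^{-4}$ and $\ln\ell_n\sim\frac12|\ln|w||$. By Eq.~\eqref{sum}, $\mathsf M=\frac12\ell_n^4\sD_nw^2+o(1)$ for $w>0$, and $\mathsf M=o(1)$ for $w\le0$. Since $\sC_n\sim\sD_n/3$,
\[
\free(K_c+w,0)-\free(K_c,0)-U_cw\sim\tfrac12a_\pm w^2|\ln|w||^{1/3}.
\]
The left side is convex in $w$, so comparison with difference quotients allows us to differentiate.

Finally, take $w=0$ and the largest permitted $\eta$. The corresponding fields $H_n\asymp\epsilon_n\ell_n^{-3}$ satisfy $\free(K_c,H_n)-\free(K_c,0)\asymp\ell_n^{-4}$. This is $o(H_n)$ and much larger than $H_n^2$. So the spontaneous magnetisation at $K_c$ is zero and the susceptibility is infinite. A finite-range Ising ferromagnet has finite susceptibility below its critical coupling and positive magnetisation above it \cite{abf}. This identifies $K_c$.
\end{proof}

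\section{The universality class}

Reference~\cite{lm} proposes two properties which might separate the Ising model from the $\phi^4$-model, namely discreteness and boundedness of the spins. It suggests the $\phi^4$-model on a finite interval as a test case. All three spin laws satisfy Eq.~\eqref{hyp}. For large fixed range they therefore have the same logarithmic exponent, amplitude ratio, energy distribution and micro-canonical curvature, up to normalisation. Neither property changes the universality class.

The argument of Ref.~\cite{lm} assumes that a minimum curvature which increases up to $L=256$ will not later decrease. By Theorem~\ref{th2}, there are 4-dimensional Ising ferromagnets where the increase continues to arbitrarily large sizes and the limit is nevertheless zero.

We can also compare our formulas with the nearest-neighbour data. This is a consistency check and not a proof. The published fits are
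\[
\max\heat_L=4.378-3.472L^{-1/5},\qquad \min\fK'=0.00371-0.098L^{-2},
\]
with $K_c\approx0.14969$. Equations~\eqref{heat} and \eqref{kmin} express these two quantities through $D_L$ and $\theta$. Solving for the latter gives
\begin{center}
\begin{tabular}{l|cccc}
$L$&32&64&128&256\\\hline
$\theta$&0.172&0.185&0.196&0.207\\
$K_c^2D_L$&2.07&2.22&2.35&2.47\\
$K_c^2D_L(1-3\theta)$&1.00&0.99&0.97&0.94
\end{tabular}
\end{center}
According to Eq.~\eqref{D} the last row should be constant at leading order. It changes by 6\% while $D_L$ changes by 19\%. The values of $\theta$ lie on both sides of $0.182$, where the curve in Eq.~\eqref{cross} is flat. This suggests that the reported limit $0.00371$ is the top of that curve.

\section{Discussion}

For finite-range Ising ferromagnets of large range, the specific heat in four dimensions diverges as predicted for the $\phi^4$ class, and both ensembles are described in the scaling window by a single distribution. The Gaussian part of the energy matters here. It is of the same order as the zero-mode part, with the universal variance $1/3$. Since $1/3>v_*-1$, the limiting entropy is strictly concave in the window.

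Our method needs a small initial coupling, which is provided by $R^{-4}$, and we have not estimated $R_0$. It therefore proves nothing about the nearest-neighbour model itself. For that model our results give predictions. The kurtosis at $K_c$, about $0.67$ in Ref.~\cite{lm}, should drift slowly towards $0.51$. The ratio of $K_c^2/\min\fK'$ to $\max\heat_L$ should tend to about $1.35$, and $\min\fK'$ should eventually decrease.

\begin{thebibliography}{99}
\bibitem{sokal} A. D. Sokal, Phys. Lett. A \textbf{71}, 451 (1979).
\bibitem{adc} M. Aizenman and H. Duminil-Copin, Ann. Math. \textbf{194}, 163 (2021).
\bibitem{dcp} H. Duminil-Copin and R. Panis, arXiv:2404.05700.
\bibitem{lk} A. I. Larkin and D. E. Khmel'nitskii, Sov. Phys. JETP \textbf{29}, 1123 (1969).
\bibitem{rgj} J. Rudnick, H. Guo, and D. Jasnow, J. Stat. Phys. \textbf{41}, 353 (1985).
\bibitem{bzj} E. Br\'ezin and J. Zinn-Justin, Nucl. Phys. B \textbf{257}, 867 (1985).
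\bibitem{lm} P. H. Lundow and K. Markstr\"om, \emph{Revising the universality class of the four-dimensional Ising model}, arXiv:2209.05292.
\bibitem{li} Z. Li, T. Xiao, Z. Zhou, S. Fang, and Y. Deng, arXiv:2408.15230.
\bibitem{gk} K. Gaw\k{e}dzki and A. Kupiainen, Commun. Math. Phys. \textbf{99}, 197 (1985).
\bibitem{ht} T. Hara and H. Tasaki, J. Stat. Phys. \textbf{47}, 99 (1987).
\bibitem{bbs} R. Bauerschmidt, D. C. Brydges, and G. Slade, J. Stat. Phys. \textbf{157}, 692 (2014).
\bibitem{park} J. Park, arXiv:2511.06321.
\bibitem{mps} E. Michta, J. Park, and G. Slade, arXiv:2306.00896.
\bibitem{lps} Y. Liu, R. Panis, and G. Slade, arXiv:2405.17353.
\bibitem{hhw} T. Hara, T. Hattori, and H. Watanabe, Commun. Math. Phys. \textbf{220}, 13 (2001).
\bibitem{bau} R. Bauerschmidt, Probab. Theory Relat. Fields \textbf{157}, 817 (2013).
\bibitem{by} D. C. Brydges and H.-T. Yau, Commun. Math. Phys. \textbf{129}, 351 (1990).
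\bibitem{brydges} D. C. Brydges, \emph{Lectures on the renormalisation group}, IAS/Park City Math. Ser. \textbf{16} (2009).
\bibitem{bs} D. C. Brydges and G. Slade, J. Stat. Phys. \textbf{159}, 589 (2015).
\bibitem{pol} J. Polchinski, Nucl. Phys. B \textbf{231}, 269 (1984).
\bibitem{kks} G. Keller, C. Kopper, and M. Salmhofer, Helv. Phys. Acta \textbf{65}, 32 (1992).
\bibitem{kp} R. Koteck\'y and D. Preiss, Commun. Math. Phys. \textbf{103}, 491 (1986).
\bibitem{bw} A. D. Bruce and N. B. Wilding, arXiv:cond-mat/9908025.
\bibitem{lm5} P. H. Lundow and K. Markstr\"om, arXiv:1502.07613.
\bibitem{royen} T. Royen, Far East J. Theor. Stat. \textbf{48}, 139 (2014).
\bibitem{abf} M. Aizenman, D. J. Barsky, and R. Fern\'andez, J. Stat. Phys. \textbf{47}, 343 (1987).
\end{thebibliography}

\end{document}
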